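# The homotopy limit problem in hermitian K-theory when 2 is not invertible

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a finitely generated commutative ring. We prove that hermitian K-theory is 2-adically the homotopy fixed points of K-theory on smooth $R$-algebras if and only if $R$ is regular at every prime containing 2. The same condition decides whether quadratic and symmetric forms have the same higher K-groups. Without any regularity hypothesis we prove the replacement conjectured by Weiss and Williams: quadratic L-theory is 2-adically the Tate construction on the fibre of the cyclotomic trace. We also prove this for integral group rings of finite groups.

## 1. Introduction

Karoubi [Kar] set out to free hermitian K-theory from the hypothesis that 2 is invertible. The obstacle he singled out is that quadratic and symmetric forms no longer agree. His periodicity theorem has since been proved for all the classical kinds of forms [II].

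A second basic structural question is Thomason's *homotopy limit problem* [Th, Wi]. Let $GW^s_{cl}(R)$ and $GW^q_{cl}(R)$ be the K-theory spectra of non-degenerate symmetric and quadratic forms on finitely generated projective modules. The problem asks whether

$$GW^s_{cl}(R)\longrightarrow K(R)^{hC_2}\tag{1}$$

is a 2-adic equivalence in positive degrees.

### Previous results

- If 2 is invertible, the answer is yes under finiteness hypotheses, with no restriction on singularities. This is due to Hu–Kriz–Ormsby [HKO] and Berrick–Karoubi–Schlichting–Østvær [BKSØ].
- Calmès, Dotto, Harpaz, Hebestreit, Land, Moi, Nardin, Nikolaus and Steimle [III] proved it for Dedekind rings in number fields. They also treated finite fields of characteristic 2, extending work of Friedlander. Related motivic computations in characteristic 2 appear in [Rö].
- For regular rings of dimension $d$, the quadratic and symmetric groups agree in degrees $\ge d+3$ [III]. Schlichting [Sc] removed the dependence on $d$ for regular rings that contain a field or are smooth over a Dedekind ring.
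- Read [Re] showed that the classical symmetric L-groups of $\mathbb Z/4$ are not eventually periodic, using an announced theorem of Harpaz–Nikolaus–Shah. By [III], this obstructs (1).
- Weiss and Williams conjectured that, under suitable hypotheses, $L^q(A)$ is 2-adically the Tate construction on $K^{inv}(A)=\mathrm{fib}(K(A)\to TC(A))$. See the introduction of [DMP]. As explained there, the announced theorem of Harpaz–Nikolaus–Shah reduces this to a Borel-completeness statement.

### New results

For a field $k$, put $\delta(k)=\mathrm{cd}_2\,k(\sqrt{-1})$ if $\operatorname{char}k\neq2$, and $\delta(k)=\log_2[k:k^2]$ if $\operatorname{char}k=2$. A scheme or commutative ring is **admissible** if it is noetherian of finite dimension and $\delta$ is bounded on its residue fields. Schemes of finite type over an admissible ring, such as $\mathbb Z$, are admissible. A scheme is **regular at 2** if its local rings of residue characteristic 2 are regular.

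**Theorem A.** *For an admissible commutative ring $R$, the following are equivalent.*

(a) *$R$ is regular at 2.*

(b) *For every smooth $R$-algebra, (1) is an isomorphism on $\pi_n(-;\mathbb Z/2^\nu)$ for all $n,\nu\ge1$.*

(c) *For $R[y]$, (1) is an isomorphism on $\pi_n(-;\mathbb Z/2)$ for all large $n$.*

(d) *For every smooth $R$-algebra, $GW^q_{cl,n}\to GW^s_{cl,n}$ is an isomorphism for all $n\ge3$.*

(e) *For $R[y]$, $GW^q_{cl,n}\to GW^s_{cl,n}$ is an isomorphism for all large $n$.*

*Conditions (a), (d) and (e) are equivalent for every commutative noetherian ring.*

**Theorem B.** *Let $X$ be an admissible scheme that is regular at 2. For the duality given by any shifted line bundle, the map $GW^s(X)\to K(X)^{hC_2}$ from homotopy-symmetric Grothendieck–Witt theory is a 2-adic equivalence.*

**Theorem C (the Weiss–Williams conjecture).** *There is a canonical 2-adic equivalence*

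$$L^q(A)\longrightarrow K^{inv}(A)^{tC_2}$$

*in each of the following cases.*

1. *$A$ is an admissible commutative ring with trivial involution and arbitrary singularities.*
2. *$A$ is a $\mathbb Z$-order with involution in a finite-dimensional semisimple $\mathbb Q$-algebra. For example, $A=\mathbb Z\pi$ with $\pi$ finite.*

The converse in Theorem A uses one polynomial variable. We do not know whether it can be omitted.

## 2. Notation and quoted results

We use Poincaré categories $(\mathcal C,Q)$ as in [I, II]. K-theory is connective, L-theory of rings has the projective decoration, and $TC$ is 2-completed. Tensor products are derived. We write $\simeq_2$ for an equivalence modulo 2, and $R/\!/(x_1,\dots,x_n)$ for the Koszul complex regarded as an animated (simplicial commutative) ring.

The duality acts on $TC$ by reflecting the cyclic bar construction. The trace is multiplicative, and it is equivariant by its uniqueness [BGT].

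**(F1)** [II, IV]. The multiplicative maps $GW\to K^{hC_2}$ and $L\to K^{tC_2}$ form a cartesian square. We write $\Psi$ for their common fibre. By cofinality, $\Psi$ is unchanged on passing to the non-connective theories. Thus $\Psi$ is Karoubi-localising and bordism-invariant. In particular $\Psi(\mathcal C,Q^{[1]})=\Sigma\Psi(\mathcal C,Q)$, as for $L$.

**(F2)** [I, III, HS]. The linear part of the homotopy-symmetric structure $Q^s$ on $\mathrm{Perf}(R)$ is represented by $M_R=R^{tC_2}$. Replacing it by $\tau_{\ge m}M_R$ gives $Q^{\ge m}$. There are equivalences of Poincaré categories $(Q^{\ge m})^{[4]}\simeq Q^{\ge m+2}$, compatible as $m$ varies. Put $Q^{gs}=Q^{\ge0}$ and $Q^{gq}=Q^{\ge2}$. On projective modules these are the groups of symmetric and quadratic forms. The connective covers of $GW^{gs}$ and $GW^{gq}$ are $GW^s_{cl}$ and $GW^q_{cl}$. Unless stated otherwise, $\Psi(X)$ refers to $Q^s$.

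**(F3)** [CHN]. The functor $\Psi$ satisfies localisation and Nisnevich descent on schemes. It satisfies dévissage for closed immersions of finite-dimensional regular noetherian schemes, because $GW^s$ and $K$ do.

**(F4)** [BKSØ]. We have $\Psi(X)\simeq_20$ for every admissible $\mathbb Z[\frac12]$-scheme with an ample family of line bundles, and for every twist by a line bundle.

**(F5)** If $\operatorname{char}k\ne2$, then $K(k)/2$ agrees with its $K(1)$-localisation above degree $\delta(k)$ [RØ]. If $\operatorname{char}k=2$, then $K_n(k)$ has no 2-torsion, and $K^M_n(k)\to K_n(k)$ has uniquely 2-divisible kernel and cokernel [GL]. In that case $K_n^M(k)/2$ and $\pi_n(K^{inv}(k)/2)$ vanish for $n>\delta(k)$ [Ka; CMM, §6].

**(F6)** [CMM]. The functor $TC/2$ commutes with filtered colimits of rings. For a henselian local ring $O$ with residue field $k$, we have $K^{inv}(O)\simeq_2K^{inv}(k)$. This vanishes modulo 2 if $k$ is separably closed of characteristic 2.

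**(F7)** If $A$ is $I$-adically complete, then $L^q(A)\simeq L^q(A/I)$ [Wa, III]. The same holds for a commutative henselian local ring and its maximal ideal; see [La]. (It follows from the complete case by Artin approximation, since $L^q$ commutes with filtered colimits.) The odd L-groups $L^q_{2i+1}$ and $L^s_{2i+1}$ of a field vanish, and the even ones are Witt groups. So $L^q(k)=0$ if $k$ is separably closed of characteristic 2.

**(F8)** Zariski and Nisnevich sheaves of spectra on a finite-dimensional noetherian scheme are hypercomplete [CM]. The presheaf $TC/2$ agrees with its étale hypercohomology [GH; CM, §5].

## 3. A formula for relative L-theory

The following is a relative form of Weiss's chain bundle theorem [We]. The formulation for Poincaré categories is due to Harpaz–Nikolaus–Shah. We include a proof so that nothing below depends on their forthcoming work.

Let $(\mathcal C,Q)$ have duality $D$ and bilinear part $B$. Let $\ell:Q\to\Lambda$ be a map to an exact functor $\Lambda=\hom(-,N)$, where $N\in\mathrm{Ind}(\mathcal C)$. Then $Q'=\mathrm{fib}(\ell)$ is a Poincaré structure with the same duality. Each object $\lambda:X\to N$ of $\mathcal C_{/N}$ gives two maps

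$$r,f:Q(DX)\to\Lambda(DX),\qquad r(\varphi)=\ell(\varphi),\quad f(\varphi)=\lambda\circ\varphi_\sharp .$$

Here $\varphi_\sharp:DX\to X$ is the map underlying $\varphi$. Let $E(X,\lambda)$ be the equaliser of $r$ and $f$.

**Proposition 3.1.** *For every $m$ there is a natural equivalence*

$$\Omega^\infty\Sigma^m\,\mathrm{cofib}\big(L(\mathcal C,Q')\to L(\mathcal C,Q)\big)\simeq\Omega^\infty\Sigma^m\operatorname*{colim}_{\mathcal C_{/N}}E .$$

*Proof.* By suspending $Q$ and $\Lambda$ we may take $m=0$. Let $\mathcal N\to\mathcal C_{/N}$ be the left fibration classified by $\Omega^\infty E$. Since $\mathcal C_{/N}$ is filtered, the right side is the classifying space $|\mathcal N|$.

*Step 1.* Form the Poincaré category

$$\mathcal P=\mathrm{Met}(\mathcal C,Q^{[1]})\times_{(\mathcal C,Q^{[1]})}(\mathcal C,Q'^{[1]}).$$

The projection from the metabolic category is a split Poincaré–Verdier projection, and $L(\mathrm{Met})=0$. By additivity, $L(\mathcal P)$ is the cofibre in the statement.

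The algebraic Thom isomorphism [I, §2.4] identifies Poincaré objects of $\mathrm{Met}(\mathcal C,Q^{[1]})$ with pairs $(Y,\varphi\in\Omega^\infty Q(Y))$. The boundary of such a pair is $Z=\mathrm{cofib}(\varphi_\sharp:Y\to DY)$ with a form $q$. The element $\ell(q)$ is the image of $\ell(\varphi)$ in the fibre sequence

$$\Lambda(DY)\to\Lambda(Y)\to\Sigma\Lambda(Z).$$

A lift of $q$ to $Q'^{[1]}$ is a nullhomotopy of $\ell(q)$. This is the same as a map $\lambda:DY\to N$ with a homotopy $\lambda\varphi_\sharp\simeq\ell(\varphi)$. So the space $\mathrm{Pn}(\mathcal P)$ of Poincaré objects is naturally the space of objects of $\mathcal N$.

*Step 2.* Recall that $\Omega^\infty L(\mathcal P)=|\mathrm{Pn}(\rho_\bullet\mathcal P)|$ [II, §4.4]. Here $P_n$ is the poset of non-empty subsets of $[n]$, and $\rho_n\mathcal C=\mathrm{Fun}(P_n^{op},\mathcal C)$ carries the Poincaré structure $Q_n(Y)=\lim_SQ(Y(S))$. Define $B_n$ and $\Lambda_n$ by the same limits, and let $D_n$ be the duality.

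The construction of $\mathcal P$ commutes with $\rho_n$. By Step 1, a point of $\mathrm{Pn}(\rho_n\mathcal P)$ consists of:

- a diagram $Y$;
- a point $\lambda$ of $\Lambda_n(D_nY)=\mathrm{nat}(B_n(-,Y),\Lambda_n)$;
- a point of the resulting equaliser of $Q_n(Y)\rightrightarrows\Lambda_n(Y)$.

A compatible family of maps $DY(S)\to N$ induces a transformation $B_n(-,Y)\to\Lambda_n$. This construction commutes with the simplicial operators, and we claim that it is an equivalence. Both sides commute with filtered colimits in $N$, so we may assume $N\in\mathcal C$. Then $\Lambda_n=B_n(-,\mathrm{const}\,DN)$. Since $B_n$ is perfect, both sides are $\hom(\mathrm{const}\,DN,Y)$. This proves the claim, and hence

$$\mathrm{Pn}(\rho_\bullet\mathcal P)\simeq\mathrm{Map}(P_\bullet,\mathcal N).$$

*Step 3.* The functor $\mathcal A\mapsto|\mathrm{Map}(P_\bullet,\mathcal A)|$ preserves finite products and takes $[1]$ to a connected space. It therefore takes natural transformations to homotopies, and so it inverts $\mathcal N\to\mathrm{Fun}([j],\mathcal N)$. Hence the bisimplicial space $\mathrm{Map}([j]\times P_n,\mathcal N)$ has realisation $|\mathrm{Map}(P_\bullet,\mathcal N)|$. Realising first in $j$ gives $|\mathrm{Fun}(P_n,\mathcal N)|\simeq|\mathcal N|$, because $P_n$ has a terminal object. ∎

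For $\mathcal C=\mathrm{Perf}(R)$, let $Q_\sharp$ be the extension of $X\mapsto Q(DX)$ to all modules by filtered colimits. The colimit in Proposition 3.1 is the equaliser of

$$r,f:Q_\sharp(N)\rightrightarrows N\otimes_RN .$$

**Corollary 3.2.** *Normal L-theory $L^{nor}=\mathrm{cofib}(L^q\to L^s)$ is a hypersheaf on the site of étale $R$-algebras.*

*Proof.* The homotopy groups of $M_R$ are alternately $R/2$ and the 2-torsion of $R$, with $R$ acting through squaring. The relative Frobenius of an étale map is invertible, so $M_S\simeq M_R\otimes_RS$ for $S$ étale over $R$. Take $N=M_S$. There is a fibre sequence

$$(M_S\otimes_SM_S)_{hC_2}\to Q^s_\sharp(M_S)\to M_S\otimes_SM_S .$$

Its outer terms are quasi-coherent in $S$, so they are hypersheaves. The equaliser is therefore a hypersheaf. ∎

## 4. Quadratic forms, symmetric forms and regularity

For a commutative ring $R$ put

$$\Delta(R)=\mathrm{cofib}\big(GW^{gq}(R)\to GW^{gs}(R)\big)\simeq\mathrm{cofib}\big(L^{gq}(R)\to L^{gs}(R)\big).$$

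If $C$ is an animated $R/\!/2$-algebra, write $F_*C$ for $C$ regarded as an $R$-algebra through $R\to C\xrightarrow{F}C$, where $F$ is Frobenius. Put $N_R=F_*(R/\!/2)$, and let $\tau$ be the swap on $N_R\otimes_RN_R$.

Let $P$ be finitely generated projective. The map $Q^{gq}(DP)\to Q^{gs}(DP)$ is the norm $\mathrm{Sym}^2P\to\Gamma^2P$. There is a cofibre sequence, natural in $(R,P)$,

$$\mathrm{Sym}^2P\to\Gamma^2P\xrightarrow{\ r\ }P\otimes_RN_R .\tag{2}$$

Indeed, for free modules over polynomial rings over $\mathbb Z$, this is the short exact sequence with $r(p\otimes p)=p\otimes1$. The general case follows by extending along sifted colimits. The map $r$ is $R$-linear when $R$ acts on the factor $N_R$ by *ordinary* multiplication.

On connective modules, $Q^{gs}_\sharp$ preserves sifted colimits, so it is the derived functor $L\Gamma^2$. Proposition 3.1 gives a long exact sequence

$$\cdots\to\pi_n\Delta(R)\to\pi_nL\Gamma^2_R(N_R)\xrightarrow{r-f}\pi_n(N_R\otimes_RN_R)\to\pi_{n-1}\Delta(R)\to\cdots\tag{3}$$

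Here $f$ is induced by $\Gamma^2P\subset P\otimes P$, and $r$ is induced by (2). Since $N_R[\frac12]=0$, all these groups are 2-primary torsion.

### The regular case

**Proposition 4.1.** *Let $R$ be noetherian and regular at 2. Then $\pi_n\Delta(R)=0$ for $n\ge3$, and $GW^{gs}_n(R)\to GW^s_n(R)$ is an isomorphism for $n\ge-1$.*

*Proof.* If $2\notin\mathfrak p$, then $N_R\otimes_R\kappa(\mathfrak p)=0$. If $2\in\mathfrak p$, choose regular parameters $x_1,\dots,x_d$ of $R_{\mathfrak p}$. Then

$$N_R\otimes_R\kappa(\mathfrak p)\simeq\big(R_{\mathfrak p}/(x_1^2,\dots,x_d^2)\big)/\!/2$$

is concentrated in degrees 0 and 1. Over a noetherian ring, the flat dimension of a bounded complex is detected on residue fields. So $N_R$ is a complex of flat modules in degrees 0 and 1. Both $L\Gamma^2N_R$ and $N_R\otimes_RN_R$ are then concentrated in degrees 0, 1 and 2. Now (3) gives the first claim.

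By (F2), the cofibre of $L^{gs}\to L^s$ has an exhaustive filtration with quotients $\Sigma^{-4j}\Delta(R)$ for $j\ge1$. It therefore vanishes in degrees $\ge-1$. ∎

### The converse

The first step uses the polynomial variable to eliminate $r$ and $f$ from the problem.

**Proposition 4.2.** *Suppose $\pi_n\Delta(R[y])=\pi_{n-1}\Delta(R[y])=0$. Then the $C_2$-module $\pi_n(N_R\otimes_RN_R)$ is induced from the trivial group.*

*Proof.* Put $S=R[y]$, $U=\pi_nL\Gamma^2_R(N_R)$ and $T=\pi_n(N_R\otimes_RN_R)$. As an $S$-module,

$$N_S=(N_R\otimes_RS)e_0\oplus(N_R\otimes_RS)e_1,$$

where $e_0$ and $e_1$ are the elements $1$ and $y$ of the ring $N_S$. By (3), the map

$$r-f:\ U[y]e_0^2\oplus T[y]e_0e_1\oplus U[y]e_1^2\longrightarrow\bigoplus_{a,b\in\{0,1\}}T[y]\,e_a\otimes e_b$$

is bijective.

The map $f$ is $S$-linear, and

$$f(ue_a^2)=f(u)\,e_a\otimes e_a,\qquad f(xe_0e_1)=x\,e_0\otimes e_1+\tau x\,e_1\otimes e_0 .$$

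The map $r$ vanishes on the middle summand, which consists of norms. By the naturality and linearity of (2),

$$r(y^{2j+b}ue_a^2)=y^j\,r(u)\,e_a\otimes e_b\qquad(b=0,1).$$

Give $y$ weight 1 and $e_a$ weight $a/2$. Then $f$ preserves weight and $r$ halves it. So the terms of weights $\frac12,1,2,4,\dots$ form a direct summand of the map.

In this summand, fix $a\in\{0,1\}$. Label the source monomial $y^{2^i-a}e_a^2$ by $z^i$. Label the target monomials $e_a\otimes e_{1-a}$ and $y^{2^i-a}e_a\otimes e_a$ by $z^0$ and $z^{i+1}$. The summand becomes a bijection

$$T\oplus U[z]\oplus U[z]\to T[z]\oplus T[z],$$
$$(x,u_0,u_1)\mapsto\big((r-zf)u_0-x,\ (r-zf)u_1-\tau x\big).$$

Let $W$ be the cokernel of $r-zf:U[z]\to T[z]$, and let $c:T\to W$ be induced by the inclusion of constants. It follows that

$$T\to W\oplus W,\qquad x\mapsto(c(x),c(\tau x))$$

is bijective. This map carries $\tau$ to the exchange of the two summands. ∎

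Call a spectrum $Z$ with $C_2$-action **Tate-bounded** if the tower of graded groups $\{\pi_*(\tau_{\ge n}Z)^{tC_2}\}_n$ is pro-zero. We use three properties.

**(T1)** Tate-bounded spectra form a thick subcategory. Indeed, for a cofibre sequence $Z'\to Z\to Z''$, the cofibres of $\tau_{\ge n}Z'\to\tau_{\ge n}Z$ interleave with the $\tau_{\ge n}Z''$. We therefore get a long exact sequence of pro-groups.

**(T2)** If $\hat H^*(C_2;\pi_nZ)=0$ for large $n$, then $Z$ is Tate-bounded. This holds because the Tate construction is the limit of its values on the Postnikov tower [NS, Lemma I.2.6].

**(T3)** The $R$-modules $E$ for which $E\otimes_RE$ is Tate-bounded form a thick subcategory. Indeed, a cofibre sequence $E'\to E\to E''$ filters $E\otimes E$ with quotients $E'\otimes E'$, the induced spectrum on $E'\otimes E''$, and $E''\otimes E''$.

The second step is a regularity criterion in the tradition of Kunz's theorem. Detecting a singularity through divided powers of a Koszul class is an idea from the work of Avramov and others on homotopy Lie algebras.

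**Theorem 4.3.** *Let $(R,\mathfrak m,k)$ be a noetherian local ring with $2\in\mathfrak m$. If $N_R\otimes_RN_R$ is Tate-bounded, then $R$ is regular.*

*Proof.* Let $x_1,\dots,x_d$ minimally generate $\mathfrak m$. Put $C=R/\!/(2,x_1,\dots,x_d)$. This is an animated $\mathbb F_2$-algebra with $\pi_0C=k$. Put $E=F_*C\otimes_RC$, regarded as a $C$-algebra through the right factor.

Since $C$ is perfect over $R/\!/2$, the module $F_*C$ lies in the thick subcategory generated by $N_R$. Also, $C$ is perfect over $R$. By (T3) and (T1),

$$E\otimes_CE\simeq(F_*C\otimes_RF_*C)\otimes_RC$$

is Tate-bounded. Suppose that $R$ is not regular. We construct an equivariant retract of $E\otimes_CE$ that is not Tate-bounded.

*A class that dies in $E$.* The Koszul homology $H_1(x_1,\dots,x_d;R)$ is non-zero. It injects into $\pi_1C$, because 2 acts on it by zero. Choose a non-zero class $\xi$, represented by $\sum a_i\varepsilon_i$, where $d\varepsilon_i=x_i$. By minimality, every $a_i$ lies in $\mathfrak m$.

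The two images of $\xi$ in $\pi_1(C\otimes_RC)$ differ by $\sum a_i(\varepsilon_i\otimes1-1\otimes\varepsilon_i)$. Each bracket is a cycle, and $\mathfrak m$ annihilates $\pi_*(C\otimes_RC)$. So the two images agree.

Frobenius is zero on the positive homotopy groups of an animated $\mathbb F_2$-algebra [BS, Proposition 11.6]. Applying $F\otimes1:C\otimes_RC\to E$ shows that the structure map $C\to E$ kills $\xi$.

Let $\Lambda=\mathbb F_2\oplus\mathbb F_2[1]$, the free animated $\mathbb F_2$-algebra on a class of degree 1. The class $\xi$ and a nullhomotopy of its image give a map of arrows

$$(\Lambda\to\mathbb F_2)\longrightarrow(C\to E).$$

*A map back.* The truncation $\tau_{\le1}C$ is a square-zero extension of $k$. It is classified by a map $L_{k/\mathbb F_2}\to\pi_1C[2]$. This map is zero, because $L_{k/\mathbb F_2}$ is a vector space in degree 0. So $\tau_{\le1}C\simeq k\oplus\pi_1C[1]$. A linear form taking $\xi$ to 1 now gives a map $C\to k\oplus k[1]=k\otimes_{\mathbb F_2}\Lambda$.

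The ring $k'=\pi_0E$ is a field extension of $k$. Maps to a discrete ring are determined on $\pi_0$, so we obtain a map of arrows

$$(C\to E)\longrightarrow(k'\otimes_{\mathbb F_2}\Lambda\to k').$$

Since $\Lambda$ is free, the composite of our two maps of arrows is extension of scalars.

Put $Z_0=\mathbb F_2\otimes_\Lambda\mathbb F_2$, with the swap action. We obtain equivariant maps

$$Z_0\to E\otimes_CE\to k'\otimes_{\mathbb F_2}Z_0$$

whose composite is extension of scalars. Thus $Z_0$ is a retract of $E\otimes_CE$.

Give the generator of $\Lambda$ weight 1. Then $Z_0$ splits equivariantly by weight, and its part of weight $i$ is $\mathbb F_2[2i]$ for each $i\ge0$. Each part has non-zero Tate construction. So $Z_0$ is not Tate-bounded, contradicting (T1). ∎

**Proof of (a)⇔(d)⇔(e) in Theorem A.** Regularity at 2 passes to smooth algebras, so Proposition 4.1 gives (a)⇒(d). Clearly (d)⇒(e).

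Assume (e). By Proposition 4.2, the Tate cohomology of $\pi_n(N_R\otimes_RN_R)$ vanishes for large $n$. The action is $R$-linear and $N_R$ commutes with localisation, so the same holds over every $R_{\mathfrak p}$. Then (T2) and Theorem 4.3 give (a). ∎

## 5. The homotopy limit problem

**Proposition 5.1.** *If $\operatorname{char}k=2$ and $d=\delta(k)$ is finite, then $\Psi(k)=0$.*

*Proof.* Since $-1=1$, the map $L^s(k)\to K(k)^{tC_2}$ is 2-periodic. The source has homotopy groups $W(k)$ in even degrees and 0 in odd degrees.

The duality acts on symbols of degree $n$ by $(-1)^n$. By (F5),

$$\hat H^j(C_2;K_n(k))=\begin{cases}K_n^M(k)/2&j\equiv n \pmod 2,\\0&\text{otherwise.}\end{cases}$$

These groups vanish for $n>d$. The Tate spectral sequence is concentrated in even total degrees, so it collapses. Hence $K(k)^{tC_2}$ has no odd homotopy. Its $\pi_0$ has a finite multiplicative filtration with graded ring $K^M_*(k)/2$.

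Let $I\subset W(k)$ be the fundamental ideal. The ring map $W(k)\to\pi_0K(k)^{tC_2}$ induces the rank modulo 2 in filtration 0. So it takes $I^n$ into filtration $n$.

The determinant identifies $\tau_{\le1}K(k)$ with the groupoid of graded lines, compatibly with duality. Therefore $\langle a\rangle-\langle1\rangle$ maps to the class of $a$ in $\hat H^1(C_2;k^\times)=k^\times/k^{\times2}$. By multiplicativity, the composite

$$K_n^M(k)/2\twoheadrightarrow I^n/I^{n+1}\to K^M_n(k)/2$$

is the identity, where the first map is Milnor's surjection. So the second map is an isomorphism. Finally, $I^{d+1}=0$ [Mi, Ka]. ∎

The Tate construction does not commute with filtered colimits in general. To pass to stalks we need uniform bounds. Let $V$ be the cofibre of the Adams map $v:\Sigma^8\mathbb S/2\to\mathbb S/2$.

**Lemma 5.2.** *Let $X$ be admissible. The spectra $K^{inv}(U)\otimes V$, for $U$ affine and étale over $X$, are bounded above by a constant depending only on $\sup\delta$. If $X$ is regular at 2, the same holds for $K(U)\otimes V$, for every étale $U$ of finite type.*

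*Proof.* Passing to non-connective K-theory changes these spectra only in degrees $\le10$, and makes them Nisnevich sheaves. By (F8) it suffices to bound their stalks. By (F6) the stalks are the values on henselian local rings $O$. The residue fields of these rings, at all primes, are separable algebraic over those of $X$, so $\delta$ remains bounded.

For fields the bound is (F5), since $V$ is $K(1)$-acyclic. Rigidity (F6) then gives the bound for $K^{inv}(O)$. This is $K(O)$ if $\frac12\in O$. If $O$ is regular, Quillen's coniveau filtration of $K(O)$ is finite, and its quotients are sums of spectra $K(\kappa(\mathfrak p))$. This gives the bound in the remaining case. ∎

We use the bounds through two observations.

**(V1)** The Tate construction commutes with filtered colimits of uniformly bounded-above spectra, since $BC_2$ has finite skeleta.

**(V2)** Suppose $Z$ is a finite extension of $L^s(\mathbb Z)$-modules, such as L-spectra, $K^{tC_2}$ and $TC^{tC_2}$. Then $Z\otimes V=0$ implies $Z\simeq_20$. Indeed, $L^s(\mathbb Z)$ is 2-locally a generalised Eilenberg–Mac Lane spectrum [TW], so $(Z/2)[v^{-1}]=0$. On the other hand, $Z\otimes V=0$ says that $v$ acts invertibly on $Z/2$.

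**Proof of Theorem B.** Shifting the duality only suspends $\Psi$. We induct on $\dim X$. By Lemma 5.2 and (V1), the stalk at $x$ of the Zariski sheaf $\Psi\otimes V$ is $\Psi(O)\otimes V$, where $O=\mathcal O_{X,x}$. The line bundle is trivial on $O$.

If $\frac12\in O$, the stalk vanishes by (F4). Otherwise $O$ is regular. By dévissage, the fibre of

$$\Psi(O)\to\Psi(\operatorname{Spec}O\smallsetminus\{x\})$$

is a shift of $\Psi(\kappa(x))$, which vanishes by Proposition 5.1. The target vanishes modulo 2 by induction. So all stalks vanish, and (F8) and (V2) give $\Psi(X)\simeq_20$. ∎

**End of the proof of Theorem A.** Theorem B and Proposition 4.1 give (a)⇒(b). Clearly (b)⇒(c).

Assume (c), so that $\Psi(R[y],Q^{gs})/2$ is bounded above. By (F1) and (F2),

$$\Psi(R[y],Q^{gq})\simeq\Sigma^4\Psi(R[y],Q^{gs}).$$

The cofibre of $\Psi(R[y],Q^{gq})\to\Psi(R[y],Q^{gs})$ is $\Delta(R[y])$. So $\Delta(R[y])/2$ is bounded above. The high homotopy groups of $\Delta(R[y])$ are then uniquely 2-divisible. They are also 2-primary torsion, so they vanish. This is (e). ∎

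**Corollary 5.3 (Bott periodicity).** *Let $R$ be admissible and regular at 2. For large $n$, the Adams map gives isomorphisms $GW_{cl,n}(R;\mathbb Z/2)\cong GW_{cl,n+8}(R;\mathbb Z/2)$, for both symmetric and quadratic forms.*

*Proof.* The spectrum $GW^s(R)\otimes V\simeq(K(R)\otimes V)^{hC_2}$ is bounded above. Apply Proposition 4.1. ∎

**Example 5.4.** Regularity cannot be dropped from Theorem B either. Let $G$ have order 2. Assembly, the Dennis trace and evaluation of free loops at the base point give equivariant maps

$$BG_+\otimes K(\mathbb F_2)/2\to K(\mathbb F_2G)/2\to C_*(BG;\mathbb F_2).$$

Their composite is an equivalence, because $K(\mathbb F_2)/2=\mathbb F_2$. So $\pi_n(K(\mathbb F_2G)^{hC_2}/2)$ contains the uncountable group $\prod_{s\ge n}H_s(BG;\mathbb F_2)$. The Grothendieck–Witt groups of a finite ring are countable.

## 6. The Weiss–Williams conjecture for commutative rings

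We first construct the map. Work on the big étale site of commutative noetherian rings, with a bound on cardinality.

**Lemma 6.1.** *The spectrum of natural transformations $L^q\to TC^{tC_2}$ is zero.*

*Proof.* Write $P^\dagger$ for the étale hypercohomology of a presheaf $P$. Suppose $P$ has 2-primary torsion homotopy groups and vanishes on $\mathbb Z[\frac12]$-algebras. On $\operatorname{Spec}S$, its homotopy sheaves are supported on $\operatorname{Spec}S/2$. That scheme has 2-cohomological dimension at most 1 [SGA4, X.5.1]. So if $P$ is $n$-connective, then $P^\dagger$ is $(n-1)$-connective.

Take $P=TC/2$. It is $(-1)$-connective, and $P=P^\dagger$ by (F8). Give $S^n$ the antipodal action. Then $(P\otimes S^n_+)_{hC_2}$ is a finite extension of shifts of $P$, so it agrees with its hypercohomology. Its map to $P_{hC_2}$ has $n$-connective cofibre. Letting $n$ grow gives $P_{hC_2}=(P_{hC_2})^\dagger$.

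Limits of hypersheaves are hypersheaves, so $P^{hC_2}$ is one, and hence so is $P^{tC_2}$. Since $TC$ is bounded below, $TC^{tC_2}$ is 2-complete. It is therefore a hypersheaf too.

Let $L'$ be the presheaf equal to $L^q$ on $\mathbb Z[\frac12]$-algebras and to zero on other rings. By (F7), $L'\to L^q$ is an equivalence on étale stalks. So it suffices to compute maps $L'\to TC^{tC_2}$. These are maps between the restrictions to $\mathbb Z[\frac12]$-algebras, where $TC$ vanishes. ∎

The composite $L^q\to L^s\to K^{tC_2}\to TC^{tC_2}$ thus has a unique natural nullhomotopy. Any natural construction by real trace methods gives this same one. We obtain a map of fibre sequences

$$\begin{array}{ccccc}L^q&\to&L^s&\to&L^{nor}\\ \downarrow&&\downarrow&&\downarrow\\ (K^{inv})^{tC_2}&\to&K^{tC_2}&\to&TC^{tC_2}.\end{array}$$

Write $\Phi\to\Psi\to\Theta$ for the sequence of vertical fibres. By Corollary 3.2 and the proof of Lemma 6.1, $\Theta$ is a hypersheaf on every small affine étale site. By (F3), $\Phi$ is then a Nisnevich sheaf there.

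**Proof of Theorem C(1).** We must show that $\Phi(A)\simeq_20$.

First let $A=k$ be a field. If $\operatorname{char}k\ne2$, then $\Phi(k)=\Psi(k)$ and (F4) applies. Suppose $\operatorname{char}k=2$. By (F6) and (F7), $\Phi(k^{sep})\simeq_20$. By Proposition 5.1, $\Psi(k^{sep})=0$. Hence $\Theta(k^{sep})\simeq_20$.

By (F5), $TC/2$ is uniformly bounded above on the separable algebraic extensions of $k$. By (F6) and (V1), the étale stalk of $\Theta/2$ is therefore $\Theta(k^{sep})/2=0$. So $\Theta(k)\simeq_20$. Since $\Psi(k)=0$, we get $\Phi(k)\simeq_20$.

Now let $A$ be any admissible ring. By Lemma 5.2 and (V1), the Nisnevich stalks of $\Phi\otimes V$ are the spectra $\Phi(O)\otimes V$ with $O$ henselian local. By (F6) and (F7), these agree with the values on the residue fields, which vanish. Then (F8) and (V2) finish the proof. ∎

## 7. Orders and group rings

We now prove Theorem C(2). We first treat semisimple algebras by finding them inside varieties.

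**Lemma 7.1.** *Let $B$ be a finite-dimensional semisimple algebra with involution over $\mathbb Q$, over $\mathbb Q_p$, or over a finite field of odd characteristic. Then $\Psi(B)\simeq_20$.*

*Proof.* Pairs of factors exchanged by the involution contribute nothing. So assume $B$ is simple, with centre $Z$ and fixed field $k\subset Z$. By Morita theory and Hilbert 90, two dualities on $\mathrm{Perf}(B)$ with the same action on $Z$ differ by a shift and a sign. A sign is equivalent to a double shift. It therefore suffices to treat one duality of each kind.

*First kind: $Z=k$.* The Brauer class of $B$ has order at most 2. Over our fields it is the class of a quaternion algebra, with associated conic $Y$. In Quillen's decomposition of $\mathrm{Perf}(Y)$, the part generated geometrically by $\mathcal O(1)$ is $\mathrm{Perf}(B)$. The duality with values in $\omega_Y^{-1}=\mathcal O(2)$ preserves this part, and the quotient is $\mathrm{Perf}(k)$. Apply localisation, and apply (F4) to $Y$ and $k$.

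*Second kind: $Z\neq k$.* We may assume that $B$ has even degree $n$. Let $Y$ be the Weil restriction to $k$ of its Severi–Brauer variety. This is a form of $\mathbb P^{n-1}\times\mathbb P^{n-1}$. The obstruction to descending $\mathcal O(1,1)$ is the corestriction of $B$. It vanishes because $B$ has an involution of the second kind. We use the duality with values in $\mathcal O(1,1)$.

Consider the full exceptional collection $\mathcal O(i,j)$, with $1-\frac n2\le i,j\le\frac n2$. There are non-zero maps from $\mathcal O(i,j)$ to shifts of $\mathcal O(i',j')$ only if $i\le i'$ and $j\le j'$. The Galois group acts through $(i,j)\mapsto(j,i)$, and the duality acts by $(i,j)\mapsto(1-i,1-j)$.

So $\mathrm{Perf}(Y)$ has a semiorthogonal decomposition into three parts, given by $i+j<1$, $i+j=1$ and $i+j>1$. The duality preserves the middle part $\mathcal D$ and exchanges the other two. The quotient by $\mathcal D$ is thus metabolic. Hence $\Psi(\mathcal D)\simeq\Psi(Y)\simeq_20$ by (F4).

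The generators of $\mathcal D$ are mutually orthogonal. So the orbit $\{\mathcal O(1,0),\mathcal O(0,1)\}$ defines a direct factor of $\mathcal D$ that is stable under the duality. This factor is $\mathrm{Perf}(B)$ with a duality of the second kind. ∎

Let $A$ be an order with involution. Put $A_p=A\otimes\mathbb Z_p$ and $\bar A_p=A_p/\mathrm{rad}\,A_p$. The categories of $p$-power torsion perfect modules over $A$ and over $A_p$ agree. So $\Psi$, for the quadratic structure, and non-connective K-theory satisfy Mayer–Vietoris for arithmetic squares.

**Step 1: $\Psi(A[\frac12])\simeq_20$.** Let $p$ be odd. Then $K(A_p)\simeq_2K(\bar A_p)$. For maximal orders this is the theorem of Suslin–Yufryakov [SY]. The general case follows from the conductor square, since $K/2$ satisfies excision and nil-invariance on $\mathbb Z[\frac12]$-algebras [Wei].

By (F7) and Lemma 7.1, both $\Psi(A_p)$ and $\Psi(A\otimes\mathbb Q_p)$ vanish modulo 2. Hence $\Psi(A[\frac12])\simeq_2\Psi(A[\frac1{2m}])$ for every $m\ge1$.

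The K-theory of a central simple algebra is a summand of that of its Severi–Brauer variety. So Lemma 5.2 bounds $K\otimes V$ from above for $A\otimes\mathbb Q$, $A\otimes\mathbb Q_p$ and $A_p$, uniformly in odd $p$. Localisation then bounds $K(A[\frac1{2m}])\otimes V$ uniformly in $m$. By (V1) and Lemma 7.1,

$$\Psi(A[\tfrac12])\otimes V\simeq\Psi(A\otimes\mathbb Q)\otimes V=0 .$$

Now apply (V2).

**Step 2: the map.** Let $S$ run over the finite étale $\mathbb Z_2$-algebras. This site has cohomological dimension 1. Let $B$ be $A_2$ or $\bar A_2$.

The homotopy groups of $THH(B\otimes_{\mathbb Z_2}S)/2$ are obtained from those of $THH(B)/2$ by base change. As in [GH], this gives hyperdescent for $TC(B\otimes_{\mathbb Z_2}S)/2$. The proof of Lemma 6.1 then shows that $TC(B\otimes_{\mathbb Z_2}S)^{tC_2}$ is a hypersheaf.

By (F7) and Morita theory, the stalk of $L^q(B\otimes_{\mathbb Z_2}S)$ is $L^q(\bar A_2\otimes_{\mathbb F_2}\bar{\mathbb F}_2)=0$. So $L^q\to TC^{tC_2}$ has a unique nullhomotopy natural in $S$. For the same reason, these nullhomotopies are compatible with $A_2\to\bar A_2$ and with Morita equivalences.

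Since $TC(A)=TC(A_2)$, this also defines the map of Theorem C for $A$. We again write $\Phi$ for the fibre. The arithmetic square gives

$$\mathrm{fib}\big(\Phi(A)\to\Phi(A_2)\big)\simeq\mathrm{fib}\big(\Psi(A[\tfrac12])\to\Psi(A\otimes\mathbb Q_2)\big)\simeq_20 .$$

**Step 3: the prime 2.** Both $K/2$ and $TC/2$ are continuous for the 2-adic filtration of $A_2$ [HM, Theorem C]. Also, $K^{inv}/2$ is nil-invariant by McCarthy's theorem. Together with (F7), this gives $\Phi(A_2)\simeq_2\Phi(\bar A_2)$.

Up to Morita equivalence, $\bar A_2$ is a product of three kinds of factors.

- *Pairs of fields exchanged by the involution.* Both $L^q$ and the Tate construction vanish.
- *Finite fields with trivial involution.* Theorem C(1) applies.
- *Finite fields with non-trivial involution.* These become exchanged pairs over a cover, so $TC^{tC_2}=0$ by descent. The even L-groups are $\mathbb Z/2$, detected by the rank, and the odd ones vanish. The higher K-groups have odd order, so $K^{tC_2}=\mathbb Z^{tC_2}$. The map is therefore an equivalence.

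Thus $\Phi(A)\simeq_20$. ∎
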